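\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
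\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Square-free levels of a reducible modular representation]{Square-free levels of a reducible mod $\ell$ modular representation for every odd prime $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be an odd prime and let $N$ be a square-free integer, possibly divisible by $\ell$. Choose a sign for each prime $p$ dividing $N$. We determine exactly when these signs are the $U_p$-eigenvalues of a newform of weight 2 for $\Gamma_0(N)$ with reducible mod $\ell$ Galois representation. For $\ell=3$ we find two obstructions with no counterpart at larger primes. The proof uses global reciprocity to put the equations of a deformation ring into an alternating normal form.
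\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A mod $\ell$ Galois representation that comes from one newform comes from newforms of many different levels. For irreducible representations these levels were described by Diamond and Taylor \cite{DT}, and the conditions on them are local. For the reducible representation $\one\oplus\chi_\ell$, where $\chi_\ell$ is the mod $\ell$ cyclotomic character, Mazur \cite{Maz} found the prime levels in weight two. At composite levels there are global obstructions. Ribet and Yoo \cite{Yoo} studied them through the following question.

\begin{ques}\label{ques}
Let $p_1,\dots,p_t$ be distinct primes with product $N$, and let $0\le s\le t$. Does some newform $f$ of weight 2 for $\Gamma_0(N)$ have $\bar\rho_f\simeq\one\oplus\chi_\ell$, with $U_{p_i}$-eigenvalue $1$ for $i\le s$ and $-1$ for $i>s$?
\end{ques}

If so, $(p_1,\dots,p_t)$ is called \emph{admissible for $s$}. The main theorem of \cite{Yoo} is a list of sufficient conditions, valid when $\ell\geq5$ and $\ell\nmid N$. We answer Question \ref{ques} for every odd $\ell$ and every tuple. The most delicate prime is $\ell=3$, where several of Yoo's conditions cease to be sufficient.

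Put
\[
P=\{p_1,\dots,p_s\},\quad Q=\{p_{s+1},\dots,p_t\},\quad P_1=\{p\in P:p\equiv1 \bmod \ell\},\quad P_0=P\setminus P_1,\quad U=P_1\cup Q,
\]
and let $r=\#P_1$ and $u=\#U$. Let
\[
B\subset H^1(\Q,\F_\ell(1))=\Q^\times/\Q^{\times\ell}\qquad\text{and}\qquad C\subset H^1(\Q,\F_\ell(-1))
\]
be, respectively, the span of $P$, and the space of classes that are trivial at $\ell$ and unramified outside $U$. Put $d=\dim C$.

Suppose that all primes of $Q$ are $\equiv-1\bmod\ell$. If $\ell\ge5$, then $d=u$ (Lemma \ref{lem:coeff}). If $\ell=3$, then $\F_3(-1)=\F_3(1)$, and $C$ consists of the products of primes in $U$ that are $\equiv\pm1\bmod 9$, taken modulo cubes. In that case $d=u$ if all primes of $U$ are $\equiv\pm1\bmod9$, and $d=u-1$ otherwise.

Let $B^0\subset B$ and $C^0\subset C$ consist of the classes that are trivial at every $p\in P_1$. Each $c\in C$ gives an alternating form $[\ ,\ ]_c$ on $B^0$, an analogue of R\'edei's triple symbol. When $\ell=3$, each $b\in B$ also gives an alternating form $[\ ,\ ]_b$ on $C^0$. Both are defined in Section \ref{sec:forms}.

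\begin{defn}\label{def:obs}
The pair $(B,C)$ is \emph{obstructed} if the following three conditions hold:
\begin{enumerate}[(a)]
\item the map $B\to\prod_{p\in P_1}H^1(\Q_p,\F_\ell(1))$ is surjective;
\item for each $p\in P_1$, the map $C\to H^1(\Q_p,\F_\ell(-1))$ is injective;
\item either $B^0=0$, or $C$ is a line $\F_\ell c$ and $[\ ,\ ]_c$ is non-degenerate.
\end{enumerate}
For $\ell=3$, the pair $(C,B)$ is \emph{obstructed} if the same holds with $B$ and $C$ interchanged.
\end{defn}

For $\ell=3$ we write $\nu(x)=(x^2-1)/3 \bmod 3$, and $\log_p$ for either surjection $\F_p^\times\to\F_3$, where $p\equiv1\bmod3$.

\begin{thm}[Necessary and sufficient conditions]\label{thm:main}
Let $\ell$ be an odd prime. The tuple $(p_1,\dots,p_t)$ is admissible for $s$ if and only if all primes of $Q$ are $\equiv-1\bmod\ell$, both $B$ and $C$ are non-zero, and none of the following holds:
\begin{enumerate}[label=\textup{(O\arabic*)}]
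\item $(B,C)$ is obstructed;
\item $\ell=3$, $d=u-1$, and $(C,B)$ is obstructed;
\item $\ell=3$, $(s,t)=(2,3)$, $P=P_1=\{p,p'\}$, $Q=\{q\}$, and
\[
\log_p(p')\bigl(\log_p(p')\nu(q)-\log_p(q)\nu(p')\bigr)\ne\log_{p'}(p)\bigl(\log_{p'}(p)\nu(q)-\log_{p'}(q)\nu(p)\bigr).
\]
\end{enumerate}
\end{thm}

Outside a short list of cases, no symbol has to be evaluated.

\begin{cor}\label{cor:shape}
Assume that all primes of $Q$ are $\equiv-1\bmod\ell$ and that $s,d\geq1$. Then the tuple is admissible for $s$, except possibly when
\begin{enumerate}
\item $d=1$ and $s$ is even, or $d=2$ and $s=2r$;
\item $\ell=3$, $d=u-1$, and either $s=1$ and $d$ is even, or $s=2$ and $d=2r$, or $s=d=r=2$.
\end{enumerate}
\end{cor}

For $\ell\ge5$ no exception has $s$ odd or $t-s\ge2$. Hence \cite[Theorem 1.6]{Yoo} holds without the conjecture on Shimura curves assumed there. For $\ell=3$ we may also let the signs vary.

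\begin{cor}\label{cor:five}
Every square-free integer $N$ with at least five prime factors is the level of a newform $f$ of weight 2 for $\Gamma_0(N)$ with $\bar\rho_f\simeq\one\oplus\chi_3$.
\end{cor}

The prime $3$ is special for the following reason. The local invariants of a Brauer class add up to zero, and this imposes an identity on the equations of our deformation ring. For $\ell=3$ the adjoint representation contains $\mu_3$ twice, so there is a second identity. The first is responsible for (O1), the second for (O2), and their interaction for (O3). We do not treat $\ell=2$, where the two residual characters coincide.

Section \ref{sec:earlier} recalls earlier work. In Section \ref{sec:methods} we derive the normal form of the equations. Necessity is proved in Section \ref{sec:nec} and sufficiency in Section \ref{sec:suff}. Section \ref{sec:ex} contains the corollaries and examples, and the appendix contains the local computations.

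\subsection{Notation}
Let $k=\overline{\F}_\ell$, with the discrete topology, and let $\cO$ be its ring of Witt vectors. Let $T$ be the set of primes dividing $N\ell$, and $G$ the Galois group of the maximal extension of $\Q$ unramified outside $T\cup\{\infty\}$. We write $\kappa$ for the $\ell$-adic cyclotomic character, $\iota$ for a complex conjugation, $G_v$ for the absolute Galois group of $\Q_v$, and $\sigma_v\in G_v$ for an arithmetic Frobenius element. We fix a primitive $\ell$th root of unity $\zeta$, and hence bases of all $\F_\ell(n)$. For $v\ne\ell$, we choose $\tau_v$ in the inertia group with $\tau_v(v^{1/\ell})=\zeta v^{1/\ell}$. The $\ell$-adic representation $\rho_f$ of a newform $f$ has determinant $\kappa$, and $\bar\rho_f$ is its semisimplified reduction. Finally,
\[
\bar\rho=\diag(\chi_\ell,1),\qquad \ad=\ad^0\bar\rho=k(1)\oplus k\oplus k(-1),
\]
the summands being the upper right, diagonal and lower left parts.

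\section{Earlier work}\label{sec:earlier}
\subsection{Results on admissible tuples}
Let $f$ be as in Question \ref{ques}. For $v\mid N$, the restriction $\rho_f|_{G_v}$ is an extension of an unramified character $\mu$ by $\kappa\mu$, where $\mu(\sigma_v)$ is the $U_v$-eigenvalue. It is ramified when $v\ne\ell$. If $\mu(\sigma_v)=-1$, then $\mu\equiv\chi_\ell$ on $G_v$, so $v\equiv-1\bmod\ell$. This necessary condition is due to Ribet. \emph{From now on we assume that it holds for all $v\in Q$.}

Let $\ell\geq5$ and $\ell\nmid N$. Ribet proved admissibility for odd $s$ when $t=s+1$, and when $t=s$ and $r\ge1$. He also settled the case $s=t=2$. Yoo proved admissibility for $s=1<t$, and for $s=2$ with $t\ge4$ even. These results appear in \cite[Theorems 1.3 and 2.3]{Yoo}, along with level raising statements for even $t$. Martin \cite[Theorem A]{Mar} treated odd $s=t$ by a mass formula, which also applies to $\ell=3$. Wake and Wang-Erickson \cite{WWE} recovered some of these cases, for $\ell\ge5$, from $R=\mathbb T$ theorems.

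\subsection{Finiteness and modularity}
We use two deep results. Both allow $\ell=3$.

\begin{thm}[Pan]\label{thm:pan}
Consider the two-dimensional pseudo-representations of $G$ that lift $1+\chi_\ell$, have determinant $\kappa$, and restrict to $G_\ell$ as a sum of two characters, of which the one lifting $1$ is unramified. Their universal ring is finite over $\Z_\ell$.
\end{thm}

This is the weight two fibre of \cite[Theorem 5.1.2]{Pan}, which gives finiteness over the Iwasawa algebra. See also \cite[Theorem 4.2.3]{Zha}, where it is used at the prime $3$.

\begin{thm}[Skinner and Wiles \cite{SW}]\label{thm:sw}
Let $\rho:G\to\GL_2(\overline{\Q}_\ell)$ be continuous and irreducible, with determinant $\kappa$ and semisimplified reduction $\one\oplus\chi_\ell$. If $\rho|_{G_\ell}$ has an unramified quotient of dimension one, then $\rho$ comes from a newform of weight 2.
\end{thm}

The strategy of combining finiteness with a lower bound on the dimension is that of Khare and Wintenberger \cite{KW}. Deo \cite{Deo} used it with these two theorems to raise levels of reducible representations in weights above two, when a certain Selmer group has dimension at most one. Our presentation by local relations follows B\"ockle \cite{Boc}, and our local conditions are versions of those in \cite{WWE}. For Massey products in the study of Eisenstein ideals see \cite{HWWE}. Equations of the type ``alternating matrix times vector'' were studied by Huneke and Ulrich \cite{HU}, and Section \ref{sec:crit} is in the spirit of the generalized principal ideal theorem of \cite{EHU}.

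\section{Deformation methods}\label{sec:methods}
\subsection{Two alternating forms}\label{sec:forms}
Let $b\in B$ and $c\in C$, with $b\in B^0$ or $c\in C^0$, and represent them by cocycles. Consider a continuous $\eta:G\to k$ for which
\begin{equation}\label{eq:heis}
\begin{pmatrix}1&\chi_\ell^{-1}b&\eta\\0&\chi_\ell^{-1}&c\\0&0&1\end{pmatrix}
\end{equation}
is a representation of $G$. For $v\in T\setminus P_1$ the character $\chi_\ell|_{G_v}$ is non-trivial. Therefore the extension $c$ splits uniquely over $G_v$ if $v\notin Q$, and $b$ does so if $v\in Q$. We obtain a subrepresentation, respectively a quotient, of \eqref{eq:heis} over $G_v$ of the form $\sm1{\eta_v}01$. The homomorphism $\eta_v:G_v\to k$ is unramified for $v\ne\ell$, because $v\not\equiv1\bmod\ell$. We require $\eta_\ell$ to be unramified as well, and put
\begin{align*}
[b,b']_c&=\sum_{v\in P_0}\ord_v(b')\,\eta_v(\sigma_v)&&(b,b'\in B^0),\\
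[c,c']_b&=\sum_{q\in Q}\ord_q(c')\,\eta_q(\sigma_q)&&(\ell=3,\ c,c'\in C^0).
\end{align*}
Two choices of $\eta$ differ by a Dirichlet character modulo $\prod_{p\in P_1}p$ with values in the additive group $k$. Such a character kills $b'$ and $c'$. So the symbols do not depend on $\eta$, and they lie in $\F_\ell$. Lemma \ref{lem:coeff} will show that $\eta$ exists and that both symbols are alternating bilinear forms.

\subsection{The deformation ring}
We consider lifts of $\bar\rho$ with determinant $\kappa$ to complete local Noetherian $\cO$-algebras with residue field $k$. A lift $\rho$ of $\bar\rho|_{G_v}$ has \emph{the prescribed type} in the following cases.
\begin{enumerate}[(i)]
\item For $v=p\in P_1$: we have $\rho(\tau_p)=1+\sm{a_p}{b_p}{c_p}{-a_p}$, so that $a_p^2+b_pc_p=0$. With $\Phi=\rho(\sigma_p)$, put
\[
g_p^\circ=\Phi_{11}-p\Phi_{22},\quad h_p^\circ=p\Phi_{11}-\Phi_{22},\quad\beta_p^\circ=(p+1)\Phi_{12},\quad\gamma_p^\circ=(p+1)\Phi_{21}.
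\]
Then
\begin{equation}\label{eq:trace}
g_p^\circ h_p^\circ+\beta_p^\circ\gamma_p^\circ=p\bigl((\tr\Phi)^2-(p+1)^2\bigr).
\end{equation}
\item For $v\in P_0\cup Q$, $v\ne\ell$: write $\rho(\sigma_v)=\theta\diag(v\alpha,\alpha^{-1})\theta^{-1}$ with $\alpha\equiv1$ and $\theta=\sm1yx1\equiv1$. This is possible in exactly one way. We require $\theta^{-1}\rho(\tau_v)\theta$ to be $\sm1{b_v}01$ if $v\in P_0$, and $\sm10{c_v}1$ if $v\in Q$. Put $g_v^\circ=\alpha^2-1$ in the first case and $h_v^\circ=v^2\alpha^2-1$ in the second.
\item For $v=\ell$: we have $\rho=\theta\sm{\kappa\psi}{*}{0}{\psi^{-1}}\theta^{-1}$ with $\theta=\sm10x1\equiv1$ and $\psi\equiv1$ unramified. On inertia $*$ is a Kummer class, and $b_\ell$ denotes its valuation. If $\ell\nmid N$, we require $b_\ell=0$. Put $\alpha=\psi(\sigma_\ell)$ and $g_\ell^\circ=\alpha^2-1$.
\end{enumerate}
Conjugation by the matrices $\diag(x,1)$ defines a \emph{weight}. Upper right entries, $b_v$ and $\beta^\circ_p$ have weight $1$. Lower left entries, $c_v$ and $\gamma^\circ_p$ have weight $-1$. Diagonal entries, $a_p$, $g_v^\circ$ and $h_v^\circ$ have weight $0$. For primes $v\notin P_1$, any term with a factor $a_v$ is to be read as zero. Put
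\begin{gather*}
e_v^+=b_vg_v^\circ-a_v\beta_v^\circ\quad(v\in P),\qquad e_v^-=c_vh_v^\circ-a_v\gamma_v^\circ\quad(v\in U),\\
e_p^0=(a_pg_p^\circ+c_p\beta_p^\circ)-(a_ph_p^\circ+b_p\gamma_p^\circ)\quad(p\in P_1).
\end{gather*}
Let $\cL_v\subset H^1(G_v,\ad)$ consist of the unramified classes if $v\ne\ell$. Let $\cL_\ell$ be spanned by the Kummer classes of units in $H^1(G_\ell,k(1))$ and the unramified classes in $H^1(G_\ell,k)$. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:local}
Let $v\in T$, and let $\fri$ be an ideal of a coefficient ring $A$ with $\m_A\fri=0$.
\begin{enumerate}
\item The lifts of the prescribed type are represented by $\Omega_v/\fj_v$. Here $\Omega_v$ is a power series ring, in homogeneous variables, over $\cO[[a_v,b_v,c_v]]/(a_v^2+b_vc_v)$, $\cO[[b_v]]$, $\cO[[c_v]]$ or $\cO$, according as $v\in P_1$, $v\in P_0$, $v\in Q$ or $v\nmid N$. The ideal $\fj_v$ is generated by those of $e_v^+,e_v^-,e_v^0$ that are defined.
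\item Twisting a lift over $A$ by a cocycle with class in $\cL_v\otimes\fri$ preserves the prescribed type and the values $a_v,b_v,c_v$.
\item Let $\Omega_v\to A$ map $\fj_v$ into $\fri$, and consider the obstruction in $H^2(G_v,\ad)\otimes\fri$ to lifting the resulting representation from $A/\fri$ to $A$. The local invariant of its upper right part is $\pm e_v^+$ if $v\in P$, and $0$ otherwise. If $\ell=3$, that of its lower left part is $\pm e_v^-$ if $v\in U$, and $0$ otherwise. The signs do not depend on $v$.
\end{enumerate}
\end{lem}

Let $R$ represent the lifts $\rho$ of $\bar\rho$ on $G$ that have the prescribed type at all $v\in T$ and satisfy $\rho(\iota)=\diag(-1,1)$. It is an algebra over
\[
\Lambda=\cO[[\,a_p\ (p\in P_1),\ b_v\ (v\in P),\ c_v\ (v\in U)\,]]/(a_p^2+b_pc_p:p\in P_1).
\]
Let $\fn$ be the maximal ideal of $\Lambda$ and $\fj$ the kernel of $\Lambda\to R$, which is a homogeneous ideal. Let $(S,\m)$ be the weight zero part of $\Lambda$. It is topologically generated by the $a_p$ and the products $b_vc_{v'}$. For $n>0$, the part of weight $n$ (resp.\ $-n$) is generated over $S$ by the monomials of degree $n$ in $b$ (resp.\ in $c$). Lifting the power series variables, we will obtain homogeneous maps $\Omega_v\to\Lambda$, through which we regard $g_v^\circ$, $e_v^+$, and so on as elements of $\Lambda$.

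\begin{prop}\label{prop:pres}
The map $\Lambda\to R$ is surjective. The ideal $\fj$ is generated by the elements $e_v^+,e_v^-,e_p^0$ together with, if $\ell=3$, one further element $e_*$ of weight $-1$. Moreover,
\begin{equation}\label{eq:recip}
\sum_{v\in P}e_v^+\in\fn\fj,\qquad\text{and}\qquad\sum_{v\in U}e_v^-\in\fn\fj\quad\text{if }\ell=3.
\end{equation}
\end{prop}
\begin{proof}
The Selmer group $H^1_\cL(\ad)$ vanishes. For $k(1)$ and $k$ this is immediate. For $k(-1)$ it holds because the $\chi_\ell^{-1}$-part of the $\ell$-class group of $\Q(\zeta)$ is trivial, by Herbrand's theorem and $B_2=1/6$ if $\ell\ge5$, and because the class number is one if $\ell=3$. A tangent vector of $R$ killing all $a_p,b_v,c_v$ is therefore a coboundary. It vanishes at $\iota$, so it is zero. This gives surjectivity.

The parts of the dual Selmer group $H^1_{\cL^\perp}(\ad(1))$ dual to $k(1)$ and $k$ also vanish. By the Greenberg--Wiles formula, the part dual to $k(-1)$ has the same dimension as $H^0(G,k(2))$. So it is zero for $\ell\ge5$, and for $\ell=3$ it is spanned by the cubic character of conductor $9$. This character is non-trivial at $3$. Poitou--Tate duality \cite[Chapter VIII]{NSW} now shows that $H^2(G,\ad)\to\bigoplus_{v\in T}H^2(G_v,\ad)$ is injective. It also shows that the cokernel $D$ of
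\[
H^1(G,\ad)\to\bigoplus_{v\in T}H^1(G_v,\ad)/\cL_v
\]
is zero for $\ell\geq5$, and is a line coming from the lower left part for $\ell=3$.

Put $\fj'=\fn\fj+\sum_v\fj_v\Lambda$. The maps $\Omega_v\to\Lambda$ give local lifts of the universal representation to $\Lambda/\fj'$, so a global lift exists. Comparing it with the local ones gives an element of $D\otimes\fj/\fj'$, which does not depend on the global lift. Its formation commutes with diagonal conjugation. Thus it is represented by an element $e_*\in\fj$ of weight $-1$, with $e_*=0$ if $\ell\ge5$. Modulo $e_*$, we can adjust the global lift so that it differs from the local ones by classes in the $\cL_v$ and is diagonal at $\iota$. By Lemma \ref{lem:local}(2) we obtain a $\Lambda$-algebra map $R\to\Lambda/(\fj',e_*)$. Hence $\fj=(\fj',e_*)$, and Nakayama's lemma gives the generators.

Finally, consider the global obstruction to lifting from $R$ to $\Lambda/\fn\fj$. The local invariants of its upper right part add up to zero. For $\ell=3$, so do those of its lower left part. By Lemma \ref{lem:local}(3), this is \eqref{eq:recip}.
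\end{proof}

\subsection{The normal form}
Let $P_*=P_1\sqcup\{*\}$, where $*$ is an extra index. Let $W$ be the affine space over $\cO$ whose points $w=(\lambda,\beta,\gamma,M,M')$ consist of
\begin{itemize}
\item a scalar $\lambda$, also written $a_*$;
\item matrices $(\beta_{pv})_{p\in P_1,v\in P}$ and $(\gamma_{pv})_{p\in P_*,v\in U}$, whose rows $\beta_p,\gamma_p$ we view as linear forms in $b$, resp.\ $c$;
\item an alternating $P\times P$ matrix $M(c)$ of linear forms in $c$, and an alternating $U\times U$ matrix $M'(b)$ of linear forms in $b$.
\end{itemize}
Define
\begin{equation}\label{eq:gh}
(g_v)_{v\in P}=\sum_{p\in P_1}a_p\beta_p+M(c)b,\qquad (h_v)_{v\in U}=\sum_{p\in P_*}a_p\gamma_p+M'(b)c.
\end{equation}
These satisfy the identities
\begin{equation}\label{eq:syz}
\sum_{v\in P}b_vg_v=\sum_{p\in P_1}a_p\beta_p(b),\qquad\sum_{v\in U}c_vh_v=\sum_{p\in P_*}a_p\gamma_p(c).
\end{equation}
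We study the following system, in which the rank condition means that the $2\times2$ minors vanish:
\begin{equation}\label{eq:sys}
\begin{gathered}
g_v=0\quad(v\in P_0),\qquad h_q=0\quad(q\in Q),\qquad\gamma_*(c)=0,\\
\rank\begin{pmatrix}b_p&a_p&\beta_p(b)&h_p\\a_p&-c_p&g_p&-\gamma_p(c)\end{pmatrix}\le1\quad(p\in P_1).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:normal}
There are $w_R\in W(S)$ and units $\epsilon_v,\epsilon_v'\in1+\m$ such that, with the coefficients $w_R$, we have
\[
g_v=\epsilon_vg_v^\circ,\quad\beta_p(b)=\epsilon_p\beta_p^\circ,\quad h_v=\epsilon'_vh_v^\circ,\quad\gamma_p(c)=\epsilon'_p\gamma_p^\circ,\quad\gamma_*(c)=0\qquad\text{in }R.
\]
The ideal $J\subset\Lambda$ defined by \eqref{eq:sys} contains $\fj$. If $\ell=3$, then $\lambda\in\m$ and $\gamma_*(c)=e_*$. If $\ell\ge5$, then $\gamma_*\equiv0\bmod\m$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:pres}, the weight one part of $\fn\fj$ is $\sum_v\m e_v^++\sum_vb_v(\fj\cap S)$. So \eqref{eq:recip} gives $\sum_v(\epsilon_ve_v^++b_vj_v)=0$ with $\epsilon_v\in1+\m$ and $j_v\in\fj\cap S$. Put $g_v=\epsilon_vg_v^\circ+j_v$, and write $\epsilon_p\beta_p^\circ=\sum_v\beta_{pv}b_v$ with $\beta_{pv}\in S$. Then the first identity in \eqref{eq:syz} holds in $\Lambda$. In other words, $(g_v)-\sum a_p\beta_p$ is a relation among the $b_v$. These form a regular sequence, as $\Lambda$ is free over $\cO[[b,c]]$. Hence the relation equals $Mb$ for an alternating matrix $M$. Taking the weight $-1$ part of $M$, we may write it as $M(c)$ with coefficients in $S$.

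For $\ell=3$, the second half of \eqref{eq:recip} similarly gives $\sum_v(\epsilon'_ve_v^-+c_vj'_v)=\lambda e_*$ with $\lambda\in\m$. Write $e_*=\gamma_*(c)$ and argue in the same way. For $\ell\ge5$, use instead $\epsilon_v'=1$, $j_v'=0$, $\lambda=1$ and $\gamma_*(c)=\sum_ve_v^-$. The last expression has coefficients in $\m$.

Each generator of $\fj$ in Proposition \ref{prop:pres} lies in $J+\fn\fj$. Hence $\fj\subset J$ by Nakayama's lemma.
\end{proof}

Let $\bar w\in W(k)$ be the reduction of $w_R$.

\begin{lem}\label{lem:coeff}
The maps $b\mapsto(\ord_vb)$ and $c\mapsto(c(\tau_v))$ identify $B\otimes k$ with $k^P$ and $C\otimes k$ with $\ker\bar\gamma_*\subset k^U$. For $b\in B$, $c\in C$ and $p\in P_1$, we have $\bar\beta_p(b)=2b(\sigma_p)$ and $\bar\gamma_p(c)=2c(\sigma_p)$. The symbols of Section \ref{sec:forms} are defined, and
\[
b'\cdot\bar M(c)b=2[b,b']_c\quad(b,b'\in B^0),\qquad c'\cdot\bar M'(b)c=2[c,c']_b\quad(\ell=3,\ c,c'\in C^0).
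\]
\end{lem}
\begin{proof}
By the definition of $R$, the upper right and lower left parts of its tangent space are $B\otimes k$ and $C\otimes k$. By the two propositions above, they are $k^P$ and $\ker\bar\gamma_*$. The formulas for $\bar\beta_p$ and $\bar\gamma_p$ follow from the definitions of $\beta_p^\circ$ and $\gamma_p^\circ$.

Now let $b\in B^0$ or $c\in C^0$, and let $A=k[y,z]/(y^2,z^2)$. Map $\Lambda$ to $A$ by sending the three groups of variables to $0$, $yb$ and $zc$. This kills the generators of $\fj$, so it gives a representation of $G$ on $A^2$. The $k$-span of $(yz,0)$, $(0,z)$ and $(1,0)$ is stable, and its twist by $\chi_\ell^{-1}$ has the form \eqref{eq:heis}. For $v\notin P_1$, the group $G_v$ acts by $\chi_\ell(1+\eta_vyz)$ on the line spanned by the first column of $\theta$ if $v\notin Q$, and on the quotient by the second column if $v\in Q$. Thus $\eta_\ell$ is unramified. Also, $g_v$ for $v\in P_0$ and $h_v$ for $v\in Q$ map to $2\eta_v(\sigma_v)yz$. Pairing \eqref{eq:gh} with $b'$, resp.\ $c'$, gives the result.
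\end{proof}

So a class $b\in B$ is trivial at $p\in P_1$ if and only if $b_p=\bar\beta_p(b)=0$, and likewise for $c\in C$. Condition (a) of Definition \ref{def:obs} becomes
\begin{equation}\label{eq:rank}
\rank(\bar\beta_{pv})_{p\in P_1,v\in P_0}=r\ \text{ in (O1)},\qquad\rank(\bar\gamma_{pq})_{p\in P_*,q\in Q}=r+1\ \text{ in (O2)}.
\end{equation}
Note also that $d=u-1$ if and only if $\bar\gamma_*\ne0$. In that case $\ell=3$, $\bar\lambda=0$, and $\bar\gamma_*$ is proportional to $(\nu(v))_{v\in U}$.

\subsection{The universal family}
Assume $s,u\geq1$. Let $X=\Spec\cO[a,b,c]/(a_p^2+b_pc_p)$. Let $X^\circ\subset X$ be the open set where $b\ne0$, $c\ne0$, and $(b_p,c_p)\neq0$ for all $p\in P_1$. It is integral, and smooth over $\cO$ of relative dimension $s+u$. Let $Z\subset W\times X^\circ$ be defined by \eqref{eq:sys}.

\begin{lem}\label{lem:bundle}
Regard $W\times X^\circ$ as a vector bundle over $\mathbb A^1\times X^\circ$, where $\mathbb A^1$ has coordinate $\lambda$. Then $Z$ is a subbundle of corank $s+u-1$.
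\end{lem}
\begin{proof}
On $X^\circ$, the first two columns of the matrix in \eqref{eq:sys} span a line. The rank condition says that the last two columns lie in this line. Since $b,c\ne0$, the values $\beta_p(b)$ can be chosen freely, and $M(c)b$ can be any vector orthogonal to $b$. So $(\beta,M)\mapsto((g_v),(\beta_p(b)))$ maps onto the bundle of rank $s+r-1$ defined by the first identity in \eqref{eq:syz}. The conditions on $g_v$ and on the third columns define a subbundle of rank $r$ in it. This accounts for corank $s-1$. In the same way, the remaining conditions have corank $u$ in $(\gamma,M')$.
\end{proof}

We make \eqref{eq:sys} explicit when $P=P_1$ has two elements, labelled $1$ and $2$, and $Q=\{q\}$. We call this the \emph{sporadic shape}. Put
\[
\Gamma_1=\gamma_{12}\gamma_{*q}-\gamma_{1q}\gamma_{*2},\qquad\Gamma_2=\gamma_{21}\gamma_{*q}-\gamma_{2q}\gamma_{*1},\qquad\Delta=\beta_{12}\Gamma_1-\beta_{21}\Gamma_2.
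\]
Adding a multiple of $\gamma_*$ to $\gamma_i$ does not change $\Gamma_i$. So by Lemma \ref{lem:coeff}, (O3) says exactly that $\Delta(\bar w)\ne0$.

Where $a_1a_2\ne0$, put $x_i=a_i/b_i$, $y_i=a_i/c_i=-1/x_i$ and $y_q=0$. Let $Y$ be the alternating matrix indexed by $1,2,q,*$ with
\[
Y_{vv'}=y_{v'}\gamma_{v'v}-y_v\gamma_{vv'}+M'(b)_{vv'},\qquad Y_{v*}=\gamma_{*v}\qquad(v,v'\in U).
\]
Then \eqref{eq:sys} is equivalent to
\begin{equation}\label{eq:spor}
\beta_{12}x_1-\beta_{21}x_2=M(c)_{12},\qquad Y\cdot(c_1,c_2,c_q,\lambda)^{\mathrm t}=0,
\end{equation}
and we have
\begin{equation}\label{eq:pf}
\Pf Y=\Gamma_1/x_1-\Gamma_2/x_2+M'(b)_{12}\gamma_{*q}-M'(b)_{1q}\gamma_{*2}+M'(b)_{2q}\gamma_{*1}.
\end{equation}

\section{Necessary conditions}\label{sec:nec}
\begin{prop}\label{prop:nec}
If the tuple is admissible for $s$, then $B$ and $C$ are non-zero and none of \textup{(O1)}, \textup{(O2)}, \textup{(O3)} holds.
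\end{prop}
\begin{proof}
Let $f$ be the newform. Choose a stable lattice in $\rho_f$, with a basis in which $\iota$ acts by $\diag(-1,1)$. The reduction is triangular. After conjugating by a diagonal matrix involving the square root of a uniformizer, we obtain a lift of $\bar\rho$ over a discrete valuation ring $V$ finite over $\cO$. Let $K$ be its fraction field.

This lift has the prescribed type at each $v\mid N$, by the local description in Section \ref{sec:earlier}. If $\ell\nmid N$, then $f$ is ordinary, since otherwise $\bar\rho_f|_{G_\ell}$ would be irreducible \cite[Theorems 2.5 and 2.6]{Edi}. The Weil bound gives $\alpha^2\ne1$, and then $b_\ell=0$ because $(\alpha^2-1)b_\ell=0$ (Appendix \ref{app}). We thus get a map $R\to V$, and with it $w\in W(V)$ lifting $\bar w$ and $(a,b,c)\in X(V)$.

As $\rho_f$ is irreducible, neither $b$ nor $c$ is zero. As it is ramified at $p\in P_1$, we have $(b_p,c_p)\ne0$. The rank condition in \eqref{eq:sys} follows from $e_p^\pm=0$ if $a_p\ne0$, and from $e_p^\pm=e_p^0=0$ if $a_p=0$. For $v\in P_0$ we have $g_v=0$, and for $q\in Q$ we have $h_q=0$, by the values of the Frobenius eigenvalues. So we have a point of $Z(K)$, at which all $a_p$ $(p\in P_1)$, $g_v$, $h_v$ and $b_vc_{v'}$ lie in $\m_V$.

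Replace $(b,c)$ by $(xb,x^{-1}c)$ so that the $b_v$ generate the unit ideal. The $c_v$ then generate an ideal $\delta V\subset\m_V$. Let $\bar b$ and $\bar c$ be the reductions of $b$ and $c/\delta$. They are non-zero elements of $B\otimes k$ and $C\otimes k$.

Suppose that (O1) holds. By \eqref{eq:rank}, the equations $g_v=0$ for $v\in P_0$ force $a_p\in\delta V$ for all $p\in P_1$. Hence $g_p\in\delta V$ too. The four products
\[
b_pc_p=-a_p^2,\quad b_p\gamma_p(c)=-a_ph_p,\quad\beta_p(b)c_p=-a_pg_p,\quad\beta_p(b)\gamma_p(c)=-g_ph_p
\]
therefore lie in $\delta\m_V$. So at each $p\in P_1$ one of $\bar b,\bar c$ is trivial. By condition (b), we have $\bar b\in B^0\otimes k$. For $b'\in B^0$, divide the equations $g_v=0$ by $\delta$, reduce them, and pair with $b'$. This gives $b'\cdot\bar M(\bar c)\bar b=0$, contradicting condition (c).

Suppose that (O2) holds. By \eqref{eq:rank}, the equations $h_q=0$ force $a_p\in\delta V$ for all $p\in P_*$, and so $h_p\in\delta V$ for $p\in P_1$. The same four products lie in $\delta\m_V$. Hence $\bar c$ lies in $C^0\otimes k$ and in the radical of $\bar M'(\bar b)$ on that space, which is again a contradiction.

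Suppose that (O3) holds, so that $\Delta\in V^\times$. Since $Z_K$ is smooth and irreducible, we may move our point slightly and assume $a_1a_2\ne0$. By \eqref{eq:spor} and \eqref{eq:pf},
\[
\beta_{12}x_1-\beta_{21}x_2\in\delta V,\qquad\Gamma_2x_1-\Gamma_1x_2\in x_1x_2V.
\]
Therefore $\max(|x_1|,|x_2|)\le\max(|\delta|,|x_1x_2|)$. If both $|x_i|\ge1$, then both $b_i=-c_i/x_i^2$ lie in $\delta V$, which is impossible. So $|x_1x_2|<\max(|x_1|,|x_2|)$, and $x_1,x_2\in\delta V$. Now $c_i=-x_i^2b_i$ and $\gamma_i(c)=-x_ih_i$ lie in $\delta\m_V$. Thus $\bar c$ is supported at $q$, and $\bar\gamma_{1q}=\bar\gamma_{2q}=\bar\gamma_{*q}=0$. This gives $\Delta(\bar w)=0$, a contradiction.
\end{proof}

\section{Sufficient conditions}\label{sec:suff}
Throughout this section $s,u\ge1$.

\subsection{A criterion for admissibility}\label{sec:crit}
Let $\cA$ be the $\cO$-algebra of functions on $Z$ generated by the coordinates of $W$, the $a_p$, and the products $b_vc_{v'}$. Let $\Sigma\subset W(k)$ be the set of $k$-points of
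\[
\Spec\cA/(\ell,\ a_p\ (p\in P_1),\ b_vc_{v'}\ (v\in P,\,v'\in U)).
\]
It is Zariski closed in $W(k)$.

\begin{prop}\label{prop:crit}
If $\bar w\in\Sigma$, then the tuple is admissible for $s$.
\end{prop}
\begin{proof}
Let $n$ be the relative dimension of $W$. By Lemma \ref{lem:bundle}, $Z$ is integral and flat over $\cO$ of relative dimension $n+1$. Its function field is obtained from that of $\cA$ by adjoining one $b_v$, which is transcendental because it has weight one. So $\cA$ has transcendence degree $n$ over $\cO$. Its completion $\widehat{\cA}$ at the point given by $\bar w$ therefore has dimension $n+1$.

The ring $\widehat\cA$ is a quotient of $S[[z_1,\dots,z_n]]$, where the $z_i$ are the coordinates of $w-w_R$. So $\widehat\cA/(z_1,\dots,z_n)$ is a quotient of $S$ of dimension at least one. Choose a prime $\fp\subset S$ containing the kernel, with $\dim S/\fp=1$. Then $\fp$ contains the value at $w_R$ of every polynomial of weight zero that vanishes on $Z$. In particular $\fp\supset J\cap S$, because $J\cap S$ is generated by products of the equations \eqref{eq:sys} with monomials.

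We claim that some $b_vc_{v'}$ is not in $\fp$. Otherwise $\fp$ contains $I=(a_p,b_vc_{v'})$, and $\fp=I$ because $S/I=\cO$. On $Z$, the $U\times U$ matrix $\diag(h_v)-(a_v\gamma_{vv'})$ kills the non-zero vector $c$. So its determinant at $w_R$ lies in $\fp$. Modulo $I$ this determinant is $\prod_{v\in U}h_v$. But $\kappa\oplus1$ is an $\cO$-point of $R$ with $a=b=c=0$, and there $h_v^\circ=v^2-1\ne0$. This proves the claim.

As $S/(J\cap S)$ is a direct summand of $\Lambda/J$, there is a prime $\mathfrak P\supset J$ of $\Lambda$ above $\fp$. Since $J\supset\fj$, we obtain a representation $\rho$ over the domain $\Lambda/\mathfrak P$. It is neither upper nor lower triangular, by the claim, and $\rho(\iota)=\diag(-1,1)$. So it is absolutely irreducible over the fraction field.

By Theorem \ref{thm:pan}, the traces of $\rho$ lie in a domain finite over $\Z_\ell$. In characteristic $\ell$ this would be a finite field. Then $\tr\rho=1+\chi_\ell$, contradicting irreducibility. So the characteristic is zero, and after extension of scalars $\rho$ is isomorphic to a continuous representation over $\overline\Q_\ell$. By Theorem \ref{thm:sw} it is $\rho_f$ for a newform $f$ of weight 2 and trivial character.

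It remains to find the level and the signs, by local-global compatibility (for the prime $\ell$, see \cite{Sai}). The representation $\rho$ is semistable at every prime, so the level is a square-free divisor of $N\ell$. For $v\mid N$ with $v\ne\ell$, the equations \eqref{eq:sys} and \eqref{eq:trace} give $\tr\rho(\sigma_v)=v+1$ if $v\in P$, and $\tr\rho(\sigma_v)=-(v+1)$ if $v\in Q$. Since $v+1>2\sqrt v$, the prime $v$ divides the level, and $U_v$ has the required eigenvalue. If $\ell\in P$, then $g_\ell=0$ gives $\psi=1$, and the same conclusion holds at $\ell$. If $\ell\nmid N$, then $b_\ell=0$. In this case $\rho|_{G_\ell}$ is crystalline, since either $\psi^2\ne1$ or the extension class is a multiple of the Kummer class of a unit. So the level is $N$.
\end{proof}

To find points of $\Sigma$ we use curves.

\begin{lem}\label{lem:curve}
Let $\tilde\lambda\in k[[z]]$, and let $(\tilde a,\tilde b,\tilde c)\in X^\circ(k((z)))$ have all $\tilde a_p$ and $\tilde b_v\tilde c_{v'}$ in $zk[[z]]$. Consider some linear forms in $(\beta,\gamma,M,M')$, with coefficients in $k[[z]]$, that vanish on the fibre of $Z$ over this point. If they have rank $s+u-1$ at $z=0$, then each of their common zeros at $z=0$, taken with $\lambda=\tilde\lambda(0)$, lies in $\Sigma$.
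\end{lem}
\begin{proof}
Choose $s+u-1$ of the forms that are independent at $z=0$. They define the fibre, by Lemma \ref{lem:bundle}, and a zero at $z=0$ lifts to $k[[z]]$. This gives a map $\cA\to k[[z]]$, which we reduce modulo $z$.
\end{proof}

\subsection{The first degeneration}
For $w\in W(k)$ and subsets $E,F\subset P_1$, put
\begin{align*}
B_F&=\{b\in k^P: b_p=\beta_p(b)=0\text{ for }p\in F\},\\
C_E&=\{c\in k^U:\gamma_*(c)=0,\ c_p=\gamma_p(c)=0\text{ for }p\in E\}.
\end{align*}
A partition $P_1=E\sqcup F$ is \emph{good} if $B_F\ne0$ and $C_E\ne0$.

\begin{prop}\label{prop:first}
Let $w\in W(k)$ satisfy $\lambda=0$ or $\gamma_*=0$, and let $P_1=E\sqcup F$ be a good partition. Then $w\in\Sigma$, except possibly in the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $E=\emptyset$, $C_\emptyset$ is a line $kc$, and $M(c)$ is non-degenerate on $B_{P_1}$;
\item $\gamma_*\ne0$, $F=\emptyset$, $B_\emptyset$ is a line $kb$, and $M'(b)$ is non-degenerate on $C_{P_1}$.
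\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the limiting equations.} Consider non-zero $b\in B_F$ and $c\in C_E$, with $b_p\ne0$ for $p\in E$ and $c_p\ne0$ for $p\in F$. Let $a\in k^{P_*}$, where $a_*$ is now an unknown independent of $\lambda$, and define $g_v,h_v$ by \eqref{eq:gh}. We claim that $w\in\Sigma$ if
\begin{align}
g_v=0\quad(v\in P_0),\qquad &g_p-a_p\beta_p(b)/b_p=0\quad(p\in E),\label{eq:plus}\\
h_q=0\quad(q\in Q),\qquad &h_p-a_p\gamma_p(c)/c_p=0\quad(p\in F),\label{eq:minus}
\end{align}
and that \eqref{eq:minus} may be omitted if $\gamma_*=0$.

Take $\tilde a_p=za_p$ for $p\in P_1$, and
\[
\tilde b_v=b_v\ (v\notin F),\quad\tilde b_p=-za_p^2/c_p\ (p\in F),\quad\tilde c_v=zc_v\ (v\notin E),\quad\tilde c_p=-z^2a_p^2/b_p\ (p\in E).
\]
Write $\tilde g_v,\tilde h_v$ for \eqref{eq:gh} along this curve. The following linear forms vanish on the fibre of $Z$:
\begin{gather*}
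z^{-1}\tilde g_v\ (v\in P_0),\quad z^{-1}\tilde g_p-\frac{a_p}{b_p}\beta_p(\tilde b)\ (p\in E),\quad\beta_p(\tilde b)+\frac{a_p}{c_p}\tilde g_p\ (p\in F);\\
z^{-1}\tilde h_q\ (q\in Q),\quad z^{-1}\Bigl(\tilde h_p-\frac{a_p}{c_p}\gamma_p(\tilde c)\Bigr)\ (p\in F),\quad z^{-1}\gamma_p(\tilde c)+\frac{a_p}{b_p}\tilde h_p\ (p\in E),\quad z^{-1}\gamma_*(\tilde c).
\end{gather*}
At $z=0$ the first line gives \eqref{eq:plus} and the equations $\beta_p(b)=0$ for $p\in F$. These have rank $s-1$, because $M(c)b$ can be any vector orthogonal to $b$. If $\gamma_*\neq0$, take $\tilde\lambda=za_*$. The second line then gives \eqref{eq:minus} and $\gamma_p(c)=0$ for $p\in E\cup\{*\}$, of rank $u$. Lemma \ref{lem:curve} applies.

If $\gamma_*=0$, we may assume $\lambda\ne0$ since $\Sigma$ is closed. Take $\tilde\lambda=\lambda$. In the second line, omit the last form and multiply the first two groups by $z$. At $z=0$ we get the $u$ independent forms $\lambda\gamma_{*v}$ for $v\notin E$, and $\gamma_p(c)+\lambda a_p\gamma_{*p}/b_p$ for $p\in E$. They vanish at $w$, so Lemma \ref{lem:curve} applies again. This proves the claim.

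\emph{Step 2: two reductions.} The connected group $\GL(k^{P\setminus F})\times\GL(k^{U\setminus E})$ acts on $W(k)$ by changes of the variables $b$ and $c$, and it preserves our hypotheses. As $\Sigma$ is closed, we may replace $w$ by a general translate. So any chosen non-zero $b\in B_F$ and $c\in C_E$ may be assumed to satisfy the non-vanishing conditions of Step 1.

Call $M$, $M'$, $(\beta_p)_{p\in E}$ and $(\gamma_p)_{p\in F}$ the \emph{free data}. They do not affect $B_F$ or $C_E$, and it suffices to solve the limiting equations for general free data. By \eqref{eq:syz}, the left sides of \eqref{eq:plus} form an element of $b^\perp\subset(k^{P\setminus F})^*$, and those of \eqref{eq:minus} an element of $c^\perp\subset(k^{U\setminus E})^*$. Thus one equation of each set is redundant. It is enough to find one choice of free data and one solution at which the derivative in $(a,b,c)$ maps onto $b^\perp\oplus c^\perp$. Indeed, the variety of solutions is then smooth over the space of free data at that point, so it dominates that space.

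We take the solution to have $a=0$. The free data will satisfy $M(c)b=0$, $M'(b)c=0$, and $\beta_p(b)=\gamma_p(c)=0$ for all $p$. The derivative is then
\begin{equation}\label{eq:der}
(\dot a,\dot b,\dot c)\longmapsto\Bigl(\sum_{p\in P_1}\dot a_p\beta_p+M(c)\dot b+M(\dot c)b,\ \ \sum_{p\in P_*}\dot a_p\gamma_p+M'(\dot b)c+M'(b)\dot c\Bigr).
\end{equation}
Put $\bar B=B_F/kb$ and $\bar C=C_E/kc$. We can prescribe independently the alternating forms $M(c)$ on $\bar B$ and $M'(b)$ on $\bar C$, and the linear maps $\bar C\to b^\perp$, $\dot c\mapsto M(\dot c)b$, and $\bar B\to c^\perp$, $\dot b\mapsto M'(\dot b)c$.

\emph{Step 3: the main case.} Suppose that it is not the case that one of $\bar B,\bar C$ is zero and the other has odd dimension. Take the free rows of $\beta$ and $\gamma$ to be zero. The directions $\dot a$ then map onto $B_F^\perp\oplus C_E^\perp$. What remains of \eqref{eq:der} is a map $\bar B\oplus\bar C\to\bar B^*\oplus\bar C^*$ with arbitrary alternating diagonal blocks and arbitrary off-diagonal blocks. We need it to be invertible. The pair $(\dim\bar B,\dim\bar C)$ is a sum of pairs $(2,0)$, $(0,2)$, $(1,1)$, $(1,2)$ and $(2,1)$. For the first three use $\sm01{-1}0$. For $(1,2)$, and symmetrically for $(2,1)$, use
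\[
\left(\begin{array}{c|cc}0&1&0\\\hline0&0&1\\1&-1&0\end{array}\right).
\]

\emph{Step 4: the remaining cases.} Suppose that $\bar C=0$ and $\dim\bar B$ is odd.

Assume first that there is some $p\in E$. Choose $M(c)$ with a radical of dimension one on $\bar B$. Choose $\beta_p$ non-zero on that radical, and put $M'(\dot b)c=-\beta_p(\dot b)\gamma_p$. Let the other free rows be zero. The direction given by $\dot b$ and $\dot a_p=\beta_p(\dot b)$ maps to $(M(c)\dot b+\beta_p(\dot b)\beta_p,\,0)$, and the form $M(c)+\beta_p\otimes\beta_p$ is non-degenerate on $\bar B$. Together with the directions $\dot a$ indexed by $F$, we obtain $b^\perp\oplus0$. Modulo this, the directions indexed by $E\cup\{*\}$ give $C_E^\perp=c^\perp$. So \eqref{eq:der} is surjective.

Assume next that $E=\emptyset$. We keep the given data. Outside case (i), we may choose $b$ in the radical of $M(c)$ on $B_{P_1}$. The restriction of $M(c)b$ to $k^{P_0}$ is then a combination of the $\beta_p$, so \eqref{eq:plus} can be solved for the $a_p$ with $p\in P_1$. The left sides of \eqref{eq:minus} lie in $c^\perp=k\gamma_*$, so they vanish for a suitable $a_*$.

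Finally, suppose that $\bar B=0$ and $\dim\bar C$ is odd. If $\gamma_*\ne0$, the two preceding paragraphs apply with the roles of $b$ and $c$ exchanged, and leave only case (ii). If $\gamma_*=0$, only \eqref{eq:plus} is needed. Its left sides lie in $b^\perp=B_F^\perp$, so it can be solved for the $a_p$ with $p\in F$.
\end{proof}

\subsection{The second degeneration}
\begin{prop}\label{prop:second}
Assume $s<2r$. Then $w\in W(k)$ lies in $\Sigma$ in each of the following cases:
\begin{enumerate}
\item $\gamma_*=0$;
\item $\lambda=0$, $u\ge2$, $t\le2r$, and the shape is not sporadic;
\item $\lambda=0$, the shape is sporadic, and $\Delta(w)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $o\in P_1$. Consider points $(a,b,c)\in X(k)$ with all coordinates non-zero, together with an unknown $a_*\in k^\times$. We claim that if $\lambda=0$, then $w\in\Sigma$ provided that
\begin{align}
\sum_{p\in P_1,\,v\in P}(\phi_v-\phi_p)\,a_p\beta_{pv}b_v&=0\quad\text{for all }\phi\in k^P,\label{eq:flow1}\\
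\sum_{p\in P_*,\,v\in U}(\phi'_v-\phi'_p)\,a_p\gamma_{pv}c_v&=0\quad\text{for all }\phi'\in k^{U\cup\{*\}}.\label{eq:flow2}
\end{align}
If $\gamma_*=0$, we claim that \eqref{eq:flow1} alone suffices.

These are the equations \eqref{eq:sys} with $M=M'=0$ and with $a_*$ in place of $\lambda$. Normalizing $\phi_o=\phi'_o=0$, we get $s-1$ and $u$ equations. They are independent, since the variables $\beta_{ov}$, $\gamma_{ov}$ $(v\ne o)$ and $\gamma_{*o}$ occur in one equation each. Use the curve $(za,b,z^2c)$ with $\tilde\lambda=za_*$. The linear forms
\[
z^{-1}\bigl(\tilde b_v\tilde g_v-\tilde a_v\beta_v(\tilde b)\bigr),\qquad z^{-3}\bigl(\tilde c_v\tilde h_v-\tilde a_v\gamma_v(\tilde c)\bigr),\qquad z^{-2}\gamma_*(\tilde c)
\]
give \eqref{eq:flow1} and \eqref{eq:flow2} at $z=0$. If $\gamma_*=0$, assume $\lambda\ne0$ as before, take $\tilde\lambda=\lambda$, omit the last form, and multiply the middle ones by $z$. They reduce to $\lambda c_v\gamma_{*v}$. Both claims now follow from Lemma \ref{lem:curve}.

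For (1) and (2), it suffices, as in Proposition \ref{prop:first}, to exhibit one $(\beta,\gamma)$ and one solution at which the derivative has full rank. Take all $a_p=b_v=1$ and all $c_v=-1$. This is a solution whenever all rows and columns of $\beta$ and $\gamma$ have sum zero. We may choose the entries with both indices different from $o$ freely, and then fill in the rest. Consider logarithmic tangent vectors with $\dot a_o=\dot b_o=\dot c_o=0$. They are subject only to $\dot b_p+\dot c_p=2\dot a_p$ for $p\in P_1$. Up to sign, the derivatives of \eqref{eq:flow1} and \eqref{eq:flow2} are
\[
\sum_{p,v\ne o}\beta_{pv}(\phi_v\dot a_p-\phi_p\dot b_v)\qquad\text{and}\qquad\sum_{p,v\ne o}\gamma_{pv}(\phi'_v\dot a_p-\phi'_p\dot c_v).
\]

Away from $o$, let $\beta$ and $\gamma$ be the adjacency matrices of directed graphs $\cG$ on $P\setminus\{o\}$ and $\cG'$ on $(U\cup\{*\})\setminus\{o\}$. Each graph will be a disjoint union of loops and of arrows $p\to v$ with $p\ne v$, covering all vertices. An arrow $p\to v$ of $\cG$ contributes the rows $\dot a_p$ and $\dot b_v$ to the derivative, and a loop at $p$ contributes $\dot a_p-\dot b_p$. The same holds for $\cG'$ with $\dot c$ in place of $\dot b$. As $\ell$ is odd, the forms $\dot a_p$, $\dot b_p$, $\dot c_p$ and $\dot a_p-\dot b_p=\dot c_p-\dot a_p$ are pairwise independent. So the derivative has full rank unless some $p\in P_1$ is the tail of an arrow in both graphs, or carries a loop in both.

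Let $P'=P_1\setminus\{o\}$. Since $\#P_0\le r-1$, we can draw arrows in $\cG$ from distinct elements of $P'$ to the elements of $P_0$. In case (1) only $\cG$ is needed, and we finish by adding loops. In case (2) we continue as follows.
\begin{itemize}
\item If $Q\ne\emptyset$, draw arrows in $\cG'$ to the elements of $Q$, from $*$ and from $\#Q-1$ unused elements of $P'$. There are enough of these because $t\le2r$.
\item Join the unused elements of $P'$ in pairs by arrows in $\cG$. At most one element $p'$ is left over.
\item If $Q=\emptyset$, draw an arrow in $\cG'$ from $*$ to $p'$, or to any element of $P'$ if none is left over. Here $P'\ne\emptyset$ since $r=u\ge2$.
\item If $Q\ne\emptyset$ and $p'$ is left over, then $P'$ has another element $p$, because the shape is not sporadic. It lies on an arrow in exactly one graph. Draw $p'\to p$ in the other.
\item Put loops at all uncovered vertices. These vertices lie in $P'$.
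\end{itemize}
Each element of $P'$ lies on an arrow and is a tail at most once. This proves (1) and (2).

In case (3), the polynomial $\Delta$ is irreducible, so we may take a general point of $\Delta=0$. We must solve \eqref{eq:spor} with $M=M'=0$, with $a_*$ in place of $\lambda$, and with all coordinates non-zero. Put $x_1=\beta_{21}$ and $x_2=\beta_{12}$. The first equation holds, and $\Pf Y=0$ by \eqref{eq:pf}. Since $Y_{q*}=\gamma_{*q}\ne0$, the matrix $Y$ has rank two. Its kernel consists of the vectors with arbitrary $c_1,c_2$ and
\[
c_q=-\frac{\gamma_{*1}c_1+\gamma_{*2}c_2}{\gamma_{*q}},\qquad a_*=\frac{\gamma_{1q}c_1/x_1+\gamma_{2q}c_2/x_2}{\gamma_{*q}}.
\]
For general $c_1,c_2$ these are non-zero. Now take $a_i=-c_i/x_i$ and $b_i=a_i/x_i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Necessity follows from Section \ref{sec:earlier} and Proposition \ref{prop:nec}. Conversely, assume that $s,d\geq1$ and that none of (O1), (O2), (O3) holds. By Proposition \ref{prop:crit}, it suffices to prove that $\bar w\in\Sigma$. Recall that $\bar\lambda=0$ or $\bar\gamma_*=0$.

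Suppose first that there is a good partition. We only have to consider the two exceptions in Proposition \ref{prop:first}. In exception (i), the space $B^0$ has even dimension at least two, and condition (c) holds for $(B,C)$. So (a) or (b) fails.
\begin{itemize}
\item If (b) fails at $p$, then $E=\{p\}$ gives a good partition to which neither exception applies.
\item If (a) fails, the first matrix in \eqref{eq:rank} has rank less than both $r$ and $\#P_0$. It is therefore a limit of matrices whose rank is larger by one. For these, $B_{P_1}$ has odd dimension, so neither exception applies.
\end{itemize}
As $\Sigma$ is closed, we get $\bar w\in\Sigma$ in both cases. Exception (ii) is treated in the same way, using the failure of (O2) and the second matrix in \eqref{eq:rank}.

Suppose now that there is no good partition. Taking $E=\emptyset$ shows that $B^0=0$, so $s\le2r$. If $s=2r$, then (a) and (c) hold for $(B,C)$. Moreover $B_{P_1\setminus\{p\}}\ne0$ for each $p\in P_1$, so $C_{\{p\}}=0$ and (b) holds too. This is (O1), which we have excluded. Hence $s<2r$, and if $\bar\gamma_*=0$ we conclude by Proposition \ref{prop:second}(1).

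If $\bar\gamma_*\ne0$, then $u=d+1\ge2$, and the same argument with (O2) gives $d<2r$. We have $\dim B_F\ge s-2\#F$ and $\dim C_E\ge d-2\#E$. The absence of a good partition therefore implies
\[
\lfloor(s-1)/2\rfloor+\lfloor(d-1)/2\rfloor\le r-1.
\]
It follows that $s+d\le3r-1$. Indeed, for $r\geq3$ we have $s+d\le2r+2$. For $r=2$ we have $s,d\le3$, and the inequality excludes $s=d=3$. For $r=1$ we have $s=d=1$. Thus $t=s+d+1-r\le2r$, and Proposition \ref{prop:second}(2) or (3) applies.\qed

\section{Corollaries and examples}\label{sec:ex}
\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor:shape}]
If $(B,C)$ is obstructed, then $\dim B^0=s-2r$ is even. If $B^0\ne0$, then $d=1$. If $B^0=0$, then $s=2r$, so $r\ge1$, and $d\le2$ by (b). This gives (1). In the same way, (O2) gives the first two cases of (2), and (O3) gives the third.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:five}]
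We may take for $Q$ any set of prime factors of $N$ that are $\equiv-1\bmod3$. There are at least $t-r-1$ such factors. By Corollary \ref{cor:shape}, it suffices to arrange that $s\ge3$ is odd and $u\ge2$. If $r\le1$, take $\#Q\in\{2,3\}$ with $t-\#Q$ odd. If $r\ge2$, take $\#Q\in\{0,1\}$ with $t-\#Q$ odd. The latter is possible unless no factor is $\equiv-1\bmod3$. In that case $s=t\ge5$ and $d\ge r-1\ge3$, and Corollary \ref{cor:shape} applies again.
\end{proof}

\subsection{Examples}
In the first three examples $\ell=3$.
\begin{enumerate}
\item The triple $(7,2,5)$ is not admissible for $s=1$. Here $B$ is spanned by $7$, and $C$ by $10$ and $35$. As $10$ is not a cube modulo $7$, the map $C\to\Q_7^\times/\Q_7^{\times3}$ is bijective, and (O2) holds. So \cite[Theorem 1.3(4)]{Yoo} does not extend to $\ell=3$, even when $C\neq0$.

\item The quadruple $(7,11,2,5)$ is not admissible for $s=2$. The space $C$ is as in (1), and $11$ is not a cube modulo $7$, so (O1) holds. Thus \cite[Theorem 1.3(5)]{Yoo} does not extend either.

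\item Take $s=2$, and logarithms to the base $2$. For $(7,13,2)$ the two sides in (O3) are $0$ and $2$, so this triple is not admissible. For $(13,19,11)$ both sides equal $1$, and the triple is admissible. A newform is provided by the elliptic curve $y^2+14xy+y=x^3$, of discriminant $11\cdot13\cdot19$.

\item Let $\ell=5$ and $Q=\{19\}$. The class in $C$ ramified only at $19$ is trivial at $41$ and non-trivial at $11$, by the computations in \cite[\S1]{WWE}. Hence $(p,41,19)$ is admissible for $s=2$ for every prime $p\ne19,41$. This agrees with the tables for $p=2,3$ in \cite[\S6.1]{Yoo}. On the other hand, $(2,11,19)$ satisfies (O1), since $2$ is not a fifth power modulo $11$.
\end{enumerate}

\appendix
\section{The local deformation rings}\label{app}
We prove Lemma \ref{lem:local}. Computations of this kind are well known; see for instance \cite{Sho}.

\subsection{Primes different from $\ell$}
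A lift is a pair $\Phi=\rho(\sigma_v)$, $\rho(\tau_v)=1+n$ satisfying the relation of the tame Galois group. In our cases $n^2=0$, so the relation is $\Phi n\Phi^{-1}-vn=0$. Let $\Omega_v$ parametrize the pairs $(\Phi,n)$ of the required form, without this relation.

For $v\in P_1$, the matrix $H=\Phi n-vn\Phi$ satisfies $H_{12}=e_v^+$, $H_{21}=-e_v^-$, $H_{11}-H_{22}=e_v^0$ and $\tr(H\Phi^{-1})=0$. Since $\tr\Phi$ is a unit, the entries of $H$ generate $\fj_v$. For $v\in P_0$ we have $\Phi n\Phi^{-1}-vn=vg_v^\circ n$. For $v\in Q$ it equals $-(v\alpha^2)^{-1}h_v^\circ n$. This proves (1).

A cocycle with unramified class vanishes on $\tau_v$. In case (ii) it changes $\theta$ only by a matrix with entries in $\fri$, and $\fri n=0$. This proves (2).

The group $H^2(G_v,\ad)$ is $\ad/(\sigma_v-v)\ad$. Under this identification the obstruction is, up to a non-zero scalar, the class of $\Phi n\Phi^{-1}-vn$. This proves (3) up to constants depending on $v$, which we determine below.

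\subsection{The prime $\ell$}
Let $L$ be a module of finite length over $\cO[[\alpha-1]]$, and let $K=\Q_\ell^{\mathrm{ur}}$. The inertia group has $\ell$-cohomological dimension one and no invariants on $L(\kappa\psi^2)$. Kummer theory therefore gives
\[
H^{i+1}(G_\ell,L(\kappa\psi^2))=H^i(K/\Q_\ell,K^\times\otimes L(\psi^2)).
\]
The uniformizer $\ell$ and the logarithm give $K^\times\otimes L=L\oplus(\cO_K\otimes_{\Z_\ell}L)$. The second summand has no higher cohomology. Its invariants form an exact, length-preserving functor of $L$, so they are naturally isomorphic to $L$. The first summand contributes the kernel of $\alpha^2-1$ to $H^1$ and its cokernel to $H^2$. The coboundaries form one more copy of $L$, split off by evaluation at an element where $\chi_\ell\ne1$.

Thus a cocycle is given by two free parameters $y_1,y_2\in L$ and an element $b_\ell\in L$ with $(\alpha^2-1)b_\ell=0$. This proves (1), with $\Omega_\ell=\cO[[b_\ell,x,y_1,y_2,\alpha-1]]$, where $b_\ell$ is omitted if $\ell\nmid N$. Twisting as in (2) changes only $x$, $y_1$, $y_2$ and $\alpha$. The obstruction in (3) is the image of the extension class under the connecting map. It lies in the upper right part, and is a constant multiple of $(\alpha^2-1)b_\ell$.

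\subsection{The constants}
Let $v\in P$. Let $\eta$ be the unramified additive character with $\eta(\sigma_v)=1$, and let $\xi$ be a Kummer cocycle of $v$. Consider the lift
\[
\left(1+\begin{pmatrix}y\eta&z\xi\\0&-y\eta\end{pmatrix}\right)\bar\rho\qquad\text{over }k[y,z]/(y,z)^2.
\]
The obstruction to lifting it to $k[y,z]/(y^2,z^2)$ is $\pm2yz\,\eta\cup\xi$, while $e_v^+=2yz$. By local class field theory, $\eta\cup\xi$ has invariant $\pm1$. These signs depend only on conventions, and not on $v$. For $\ell=3$ and $v\in U$, put $z\xi$ in the lower left corner instead, so that $e_v^-=2yz$. This completes the proof of (3).\qed

\end{document}
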